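\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbf R}
\newcommand\C{\mathbf C}
\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\renewcommand\P{\mathbf P}
\newcommand\E{\mathbf E}
\newcommand\eps{\varepsilon}
\newcommand\GL{\operatorname{GL}}
\newcommand\Ad{\operatorname{Ad}}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\title[Inhomogeneous walks in linear groups]{Stretched exponential anti-concentration of inhomogeneous random walks in linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inverse Littlewood--Offord theorem, with optimal rank and size, for inhomogeneous random walks in $\GL_d$ over any field whose concentration probability is at least $\exp(-n^c)$. In characteristic zero, at a polynomial cost in the size, we reach $\exp(-cn^{1/3}/\log^2n)$. The exponent $1/3$ is sharp, and removing the logarithm is equivalent to Lehmer's conjecture.
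\end{abstract}

\maketitle

\section{Introduction}

Let $\xi_1,\dots,\xi_n$ be independent random elements of a group $G$. The law $\mu_i$ of $\xi_i$ has finite support $A_i$ and is otherwise arbitrary. The concentration probability of the walk is
$$\rho:=\max_{g\in G}\P(\xi_1\cdots\xi_n=g).$$

For sums of non-zero real numbers with random signs, Erd\H os \cite{Er} proved that $\rho=O(n^{-1/2})$. The inverse theorems of Tao and Vu \cite{TV} and of Nguyen and Vu \cite{NV} show that if $\rho\ge n^{-A}$, then most of these numbers lie in a progression of bounded rank and of size $O(\rho^{-1})$. In general groups one uses the following notions from \cite{BGT,Tao}.

\begin{definition}[coset nilprogression]
The progression $P=P(u_1,\dots,u_k;N)$, of \emph{rank} $k$, consists of the values of all words using each $u_i^{\pm1}$ at most $N$ times in total. Put $P_\lambda=P(u_1,\dots,u_k;\lambda N)$. If the $u_i$ normalize a finite group $H$ and generate a nilpotent group of step $s$ modulo $H$, then $HP$ is a \emph{coset nilprogression} of step $s$. For a finite non-empty $X\subset G$ put
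$$\|g\|_{HP,X}:=\inf\big\{\lambda:\ \exists\sigma\in\operatorname{Sym}(X)\ \forall x\in X,\ g\in xHP_\lambda\sigma(x)^{-1}\big\}.$$
\end{definition}

This norm is symmetric and subadditive. The elements of finite norm form a group which permutes the cosets $x\langle HP\rangle$. That group has a subgroup of index at most $|X|$ inside a conjugate of $\langle HP\rangle$, so it is virtually nilpotent.

\subsection{Non-abelian results}
Erd\H os's bound was extended to matrices by Tiep and Vu \cite{TiepVu}, and to all groups by Ju\v skevi\v cius and \v Semetulskis \cite{JS}. Tao \cite{Tao} proved an inverse theorem for identical symmetric steps. Our starting point is the main theorem of Nguyen \cite{Ng} on inhomogeneous walks. It assumes that $\rho\ge n^{-A}$ and that all atoms of the $\mu_i$ exceed $n^{-\eps^3}$. Its conclusion provides $HP$ of bounded rank and step with $|HP|=O(\rho^{-1})$, a set $X$ of bounded size, and $n^{1-O(\eps)}$ consecutive indices at which $\|a{a'}^{-1}\|_{HP,X}\le1$ for $a,a'\in A_i$.

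We extend this description from polynomial to stretched exponential probabilities when $G$ is linear. Two earlier results on linear groups are closest. Becker and Breuillard \cite[Theorem 1.4]{BB} proved over local fields that $\rho\le\exp(-c\sum\beta_i)$, where $1-\beta_i$ is the largest $\mu_i$-mass of a coset of a virtually solvable group. This concerns each step separately, and $\beta_i=0$ for two-valued steps. Eberhard, Murphy, Pyber and Szab\'o \cite{EMPS} cover a set of tripling $K$ by $K^{O(1)}$ cosets of a finite-by-nilpotent group. The usual pigeonhole argument gives $K=\rho^{-O(1/\log n)}$, so this number of cosets exceeds $n$ once $\log\rho^{-1}$ is much larger than $\log^2n$.

Any such description has to allow for a change of coordinates. Replacing $\xi_i$ by $g_{i-1}^{-1}\xi_ig_i$ does not change $\rho$. For example, in a free group $\langle u,v\rangle$, uniform steps on $v^{1-i}\{1,u\}v^i$ give $\rho\asymp n^{-1/2}$, while the quotients $a{a'}^{-1}$ at two adjacent indices generate a free group of rank two. The statement in \cite{Ng} therefore needs the elements $g_i$ as well.

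\begin{definition}[confinement]
An interval $(a,b]$ of indices is \emph{$(\delta,\lambda)$-confined} by $(HP,X)$ if there are $g_a,\dots,g_b\in G$ such that, with probability at least $1-\delta$,
$$\|g_i\,\xi_{i+1}\cdots\xi_j\,g_j^{-1}\|_{HP,X}\le\lambda\quad\text{for all }a\le i<j\le b.$$
\end{definition}

If all atoms of the $\mu_i$ exceed $\delta$, then every value of every step occurs on this event. In that case \emph{every} element of $g_{i-1}A_ig_i^{-1}$ has norm at most $\lambda$. Here is our main result.

\begin{theorem}[inverse theorem over any field]\label{thm:A}
For $d\ge1$ and $0<\eps<1/2$ there is $C$ with the following property. Let $G\le\GL_d(F)$ for a field $F$, let $L\ge2$ and $0<\delta<1$, and suppose that
$$\rho\ge e^{-L}\qquad\text{and}\qquad t\ge L^C.$$
Put $r=2+L/\log t$. One can delete at most $t/\delta$ indices from $[1,n]$ so that each remaining interval is $(\delta,t^{-1/2+\eps})$-confined by a pair $(HP,X)$ in $G$ for which
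\begin{enumerate}
\item $HP$ has step $O(1)$ and rank $O(r)$;
\item $|X|\le r^{O(1)}$;
\item $|X|\,|HP|\le2e^L$.
\end{enumerate}
All constants depend only on $d$ and $\eps$.
\end{theorem}

To compare with \cite{Ng}, suppose that the atoms exceed $n^{-\eps/2}$ and take $t=\delta^{-1}=n^{\eps/2}$. We obtain a structured interval of length $\gg n^{1-\eps}$ whenever $\rho\ge\exp(-n^{\eps/2C})$. When $\rho\ge n^{-A}$, the rank and $|X|$ are bounded.

\begin{example}
The size and the rank are optimal up to constants. If all steps are uniform on one finite subgroup, then confining even one step with $\lambda<1$ requires $|X||HP|\ge(1-\delta)\rho^{-1}$.

Next let $G=\C^\times$, and let the steps be uniform on $\{1,u\}$, where $u$ runs cyclically through $k\le n^c$ primes. We can take $L=k\log n$, $t=n^{1/2}$ and $\delta=1/4$. Some remaining interval has length at least $k$, so all $k$ primes have finite norm for its pair. Its rank is then at least $k=L/(2\log t)$.
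\end{example}

In characteristic zero we determine the range up to a logarithm.

\begin{theorem}[inverse theorem in characteristic zero]\label{thm:B}
If $F$ has characteristic zero, then Theorem \ref{thm:A} holds for all
$$t\ge CL^3(\log L)^6,$$
with (3) replaced by $|X||HP|\le e^{O(L)}$.
\end{theorem}

For fixed $\delta$ this is non-trivial down to $\rho=\exp(-cn^{1/3}/\log^2n)$. Write $m(\alpha)$ for the logarithmic Mahler measure of an algebraic number $\alpha$. Lehmer's conjecture says that $m(\alpha)\gg1$ unless $\alpha$ is zero or a root of unity.

\begin{theorem}[sharpness of the range]\label{thm:C}
Theorem \ref{thm:B} fails in $\GL_2(\C)$ for $t=cL^3$ with $c>0$ small. It holds for every $d$ under the hypothesis $t\ge CL^3$ if and only if Lehmer's conjecture is true.
\end{theorem}

The exponent $1/3$ is familiar from homogeneous walks on solvable groups. The link between growth and Lehmer's conjecture is due to Breuillard \cite{Br2} and to Breuillard and Varj\'u \cite{BV}. We also record a forward bound in the shape of \cite{TiepVu}.

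\begin{corollary}[forward bound over any field]\label{cor}
Let $G\le\GL_d(F)$. Suppose that each $A_i$ contains $1$ and that all atoms exceed $p_0>0$. Suppose that no $w$ consecutive supports generate a group $\Gamma$ having subgroups $H\trianglelefteq N$ with $N/H$ nilpotent and $[\Gamma:N]|H|\le s$. Then, for some $c=c(d)>0$,
$$\rho\le15\max\big\{1/s,\ \exp(-(p_0n/w)^c)\big\}.$$
\end{corollary}

Our results have three limitations. They concern linear groups: Theorem \ref{thm:A} for all groups would imply that groups of growth at most $\exp(n^c)$ are virtually nilpotent, an open weak form of Grigorchuk's gap conjecture. We do not reach the exponent $1/3$ in positive characteristic. Finally, we do not put our progressions, whose rank is unbounded, in the normal form used in \cite{Ng}.

\subsection{Method of proof}
The proof of Theorem \ref{thm:A} does not use the structure theorem of \cite{BGT}. It has three steps.
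\begin{enumerate}
\item A martingale argument traps the walk, on each interval, in a set $S$ which almost fixes a measure of large $\ell^2$ norm. A high power of $S$ then has at most $2e^L$ elements. The semi-metric used here comes from \cite{Tao,Ng}.
\item We show that $\langle S\rangle$ has a subgroup of small index which is nilpotent modulo a finite group of small diameter. On each unipotent layer, either the action has small order or the short elements generate a finite group of small diameter.
\item A lattice argument replaces $S$ by $O(r)$ generators.
\end{enumerate}
For Theorem \ref{thm:B} we show that a much weaker almost invariance already gives $|S^{L^B}|\le e^{O_B(L)}$ for every $B$.

\medskip
\noindent{\bf Notation.} Implied constants may depend on $d$ and $\eps$, but not on the field. We write $S^R$ for the $\lfloor R\rfloor$-fold product set, and $R\cdot S$ for its additive analogue. The characteristic of $F$ is $p\ge0$.

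Sections \ref{sec:1}, \ref{sec:2} and \ref{sec:3} contain the three steps. Theorem \ref{thm:B} is proved in Section \ref{sec:zero}, and the remaining statements in Section \ref{sec:last}.

\section{Proof of Theorem \ref{thm:A}: first step}\label{sec:1}

In this section $G$ is any group. For a finitely supported probability measure $\phi$ write $\phi g=\phi*\delta_g$ and
$$|g|_\phi:=\|\phi g-\phi\|_2/\|\phi\|_2.$$
This quantity is symmetric and subadditive. Call a finite symmetric set $S\ni1$ \emph{$(L,R)$-stable} if some $\phi$ with $\|\phi\|_2^2\ge e^{-L}$ satisfies $|s|_\phi\le1/R$ for all $s\in S$.

\begin{claim}\label{cl:stable}
For such $S$ and $\phi$ we have $|S^R|\le2e^L$. If $\nu$ is a symmetric probability measure and $|g|_\phi\le\eta\le1$ on its support, then $\nu^{*2K}(1)\ge e^{-L-2K\eta^2}$ for all $K\ge1$.
\end{claim}

\begin{proof}
Every $g\in S^R$ has $\langle\phi g,\phi\rangle\ge\|\phi\|_2^2/2$, while $\sum_g\langle\phi g,\phi\rangle=1$. This gives the first bound. Convolution by $\nu$ is self-adjoint, and $\langle\phi*\nu,\phi\rangle\ge(1-\eta^2/2)\|\phi\|_2^2$. By Young's inequality, and Jensen's inequality for the spectral measure,
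$$\nu^{*2K}(1)=\|\nu^{*K}\|_2^2\ge\|\phi*\nu^{*K}\|_2^2\ge(1-\eta^2/2)^{2K}\|\phi\|_2^2.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:trap}
Let $\rho\ge e^{-L}$, where $L,R\ge1$ and $0<\delta<1$. One can delete at most $65LR^2/\delta$ indices so that each remaining interval $(a,b]$ has an $(L,R)$-stable set $S$ and elements $g_a,\dots,g_b$ with
$$\P\big(g_i\xi_{i+1}\cdots\xi_jg_j^{-1}\in S\text{ for all }a\le i<j\le b\big)\ge1-\delta.$$
\end{lemma}

\begin{proof}
Put $f_0=\delta_1$ and $f_j=\mu_1*\dots*\mu_j$. The norms $\|f_j\|_2$ are non-increasing. Let $k$ be the last index with $\|f_k\|_2^2\ge e^{-L}$. If $k<n$, delete $k+1$. By Cauchy--Schwarz, $\|\mu_{k+2}*\dots*\mu_n\|_2^2\ge e^{-L}$. The conclusion is invariant under reversing and inverting the steps. It therefore suffices to treat $[1,k]$ with $32LR^2/\delta$ deletions.

Put $\gamma=\delta/(32R^2)$. Delete each $j\le k$ at which $\lfloor\gamma^{-1}\log\|f_j\|_2^{-2}\rfloor$ increases; there are at most $L/\gamma$ of them. On a remaining interval, $\|f_a\|_2^2\le e^\gamma\|f_b\|_2^2$. As $j$ decreases from $b$ to $a$, the functions $f_j\xi_{j+1}\cdots\xi_b-f_b$ form an $\ell^2$-valued martingale of mean zero. Its final second moment is $\|f_a\|_2^2-\|f_b\|_2^2\le2\gamma\|f_b\|_2^2$. By Doob's inequality, with probability at least $1-\delta$,
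\begin{equation}\label{eq:good}
\|f_j\xi_{j+1}\cdots\xi_b-f_b\|_2\le\|f_b\|_2/(4R)\qquad(a\le j\le b).
\end{equation}

Fix one outcome $(x_j)$ satisfying \eqref{eq:good}, and put $g_j=(x_{j+1}\cdots x_b)^{-1}$ and $\phi=f_b$. Then $\|f_j-\phi g_j\|_2\le\|\phi\|_2/(4R)$. Hence on the event \eqref{eq:good} the elements $h_j=g_j\xi_{j+1}\cdots\xi_b$ satisfy $|h_j|_\phi\le1/(2R)$. Let $S$ consist of all values of the $h_ih_j^{-1}$ on this event.
\end{proof}

\section{Proof of Theorem \ref{thm:A}: second step}\label{sec:2}

This section and the next prove the following statement about growth.

\begin{theorem}\label{thm:growth}
There is $C_0=C_0(d)$ with the following property. Let $S\subset\GL_d(F)$ be finite and symmetric with $1\in S$. Let $L\ge2$, let $M\ge\max\{L,C_0\}$ be an integer, and suppose that $|S^{M^{C_0}}|\le e^L$. Put $r=2+L/\log M$. For each $\tau\ge1$ there is a pair $(HP,X)$ in $\langle S\rangle$ of step $O(1)$ and rank $O(r)$ such that
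$$|X|\le r^{O(1)},\qquad|X||HP|\le|S^{\tau M^{C_0}}|,\qquad\max_{s\in S}\|s\|_{HP,X}\le1/\tau.$$
\end{theorem}

We may take $F$ algebraically closed. We use four known results.

\begin{itemize}
\item[(A)] (Breuillard \cite[Theorem 1.1]{Br}.) For any finite symmetric $S\ni1$ in $\GL_d(F)$, either $\langle S\rangle$ is virtually solvable, or $S^{O_d(1)}$ contains two elements freely generating a free group.
\item[(B)] (Larsen--Pink \cite[Theorem 0.2]{LP}.) A finite $\Phi\le\GL_d(F)$ has normal subgroups $\Phi_3\le\Phi_2\le\Phi_1$ such that $[\Phi:\Phi_1]=O_d(1)$, the group $\Phi_1/\Phi_2$ is a direct product of finite simple groups of Lie type in characteristic $p$, the group $\Phi_2/\Phi_3$ is abelian, and $\Phi_3$ is a $p$-group. If $p=0$, then $\Phi_1=\Phi_2$ and $\Phi_3=1$.
\item[(C)] (Pyber--Szab\'o \cite{PS}; see also \cite{BGTlin}.) A symmetric generating set $A\ni1$ of a finite simple group of Lie type satisfies $|A^3|\ge|A|^{1+c}$ unless $A^3$ is the whole group. Here $c>0$ depends only on the rank.
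\item[(D)] (Breuillard--Varj\'u \cite[Theorem 5]{BV}, with subadditivity of entropy.) For algebraic $\alpha$, the sums $\sum_{i<J}\epsilon_i\alpha^i$ with $\epsilon_i\in\{0,1\}$ take at least $\exp(cJ\min\{1,m(\alpha)\})$ values. By Dobrowolski \cite{Do}, $m(\alpha)\gg\log^{-3}(3\deg\alpha)$ unless $\alpha$ is zero or a root of unity.
\end{itemize}

By (A), the group $\langle S\rangle$ is virtually solvable.

\begin{lemma}\label{lem:series}
A virtually solvable subgroup of $\GL_d(F)$ has a subgroup $\Gamma$ of index $O(1)$ with normal subgroups $Z_0\ge Z_1\ge\dots\ge Z_h=1$, where $h=O(1)$, such that:
\begin{enumerate}
\item $\Gamma/Z_0$ is finite and has $O(1)$ composition factors. Each has order $O(1)$ or is of Lie type in characteristic $p$ and of rank $O(1)$.
\item $Z_0$ is triangularizable and $Z_1$ is unipotent. The group $Z_0/Z_1$ is central in $\Gamma/Z_1$ and embeds in $(F^\times)^d$.
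\item For $i\ge1$, the group $Z_i/Z_{i+1}$ embeds equivariantly in an irreducible $F\Gamma$-module of dimension at most $d^2$ on which $Z_0$ acts by scalars.
\end{enumerate}
\end{lemma}

\begin{proof}
If a composition factor of $F^d$ is imprimitive, pass to the subgroup preserving each of its blocks. The index is at most $d!$, and the composition length increases. We thus reach a group $\Gamma$ for which all composition factors $V_j$ are primitive.

Let $Z_0$ consist of the elements acting by scalars on every $V_j$, and $Z_1$ of those acting trivially. This gives (2). Filter the block unipotent group with quotients $\operatorname{Hom}(V_j,V_k)$, refine these into irreducible modules, and intersect with $\Gamma$. This gives (3).

The identity component of the Zariski closure of the image of $\Gamma$ in $\GL(V_j)$ is solvable and normal. By the theorems of Clifford and Lie--Kolchin, and by primitivity, it is scalar. So the image of $\Gamma$ in $\operatorname{PGL}(V_j)$ is finite. Apply (B) to its preimage $\Phi$ in $\operatorname{SL}(V_j)$. Irreducibility gives $\Phi_3=1$, and primitivity makes $\Phi_2$ scalar. Thus $\Phi_1/\Phi_2$ embeds in $\operatorname{PGL}(V_j)\le\GL_{d^2}(F)$. This bounds the number and the ranks of its simple factors, because $\GL_D(F)$ contains at most $D^2$ pairwise commuting non-abelian subgroups (consider the chain of centralizer algebras). As $\Gamma/Z_0$ is a subdirect product of these projective images, (1) follows.
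\end{proof}

Fix such a subgroup $\Gamma$ of $\langle S\rangle$. Call a set \emph{short} if it lies in $S^{M^{O(1)}}$, with an exponent that depends on $d$ but not on $C_0$. A subset of a quotient is short if it is the image of a short set. We enlarge the exponent only $O(1)$ times, and choose $C_0$ last. Thus \emph{short sets have at most $e^L$ elements}. Two principles will be used repeatedly.

\begin{itemize}
\item \emph{Schreier's lemma.} In a group with a short generating set, a subgroup with a short transversal has a short generating set. This applies to every subgroup of index $M^{O(1)}$.
\item \emph{Doubling} (compare Milnor \cite{Mi}). If some subgroups of an abelian group lie in one short set, then their sum is short. Indeed, each summand that enlarges the sum at least doubles it, and a sum of at most $2L$ summands is short. So at most $2L$ are needed.
\end{itemize}

Let $S_\Gamma\ni1$ be a short symmetric generating set of $\Gamma$. The quotient $\Gamma/Z_0$ is short. To see this, descend its composition series. By (C), a short generating set fills the next factor after $O(\log L)$ triplings, as otherwise it would grow beyond $e^L$. Schreier's lemma then gives short generators of the next term.

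The following lemma lifts an eigenvalue to characteristic zero. Using Dobrowolski's bound modulo a prime goes back to Konyagin \cite{Ko}.

\begin{lemma}\label{lem:scalar}
Let $\lambda\in F^\times$. Suppose that the integer polynomials of degree less than $2M^2$ with coefficients in $[-2M^3,2M^3]$ take at most $e^{d^2L}$ values at $\lambda$. Then either these values contain a non-zero additive group, or $\lambda$ has order $O(r^2)$.
\end{lemma}

\begin{proof}
Call an integer polynomial a \emph{relation} if it vanishes at $\lambda$ and has coefficients in $[-M,M]$. Let $\mathcal V$ be the rational span of the relations of degree less than $2M^2$. After subtracting an integer combination of a basis of relations, an element of $\mathcal V\cap\Z[x]$ has coefficients of size at most $2M^3$. The values of $\mathcal V\cap\Z[x]$ at $\lambda$ form an additive group. We may therefore assume that they are all zero.

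By pigeonhole there is a non-zero relation $f$ of degree $O(r)$, which is less than $M$. Let $g\in\Z[x]$ be the primitive greatest common divisor, in $\Q[x]$, of the relations of degree less than $M^2$. Write $g=\sum a_if_i$ with such relations $f_i$, and reduce each $a_i$ modulo $f$. This gives $g=\sum a_i'f_i+bf$, with all terms of degree less than $2M^2$. Hence $g\in\mathcal V$, and so $g(\lambda)=0$.

Choose an irreducible factor $g_1\in\Z[x]$ of $g$ vanishing at $\lambda$, and a complex root $\alpha$ of $g_1$. Then $\alpha\ne0$ and $\deg\alpha=O(r)$. Every relation of degree less than $M^2$ vanishes at $\alpha$. So the sums $\sum_{i<M^2}\epsilon_i\alpha^i$ take at most $e^{d^2L}\le e^{d^2M}$ values. By (D), $\alpha$ is a root of unity. Its order $q$ satisfies $\varphi(q)=O(r)$, so $q=O(r^2)$. Since $g_1$ divides $x^q-1$, we have $\lambda^q=1$.
\end{proof}

Let $V$ be a module from Lemma \ref{lem:series}(3), and let $\mathcal A$ be the image of $\Z\Gamma$ in $\operatorname{End}(V)$. Call a subset of $\mathcal A$ short if its members are signed sums of $M^{O(1)}$ images of elements of a short set.

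\begin{lemma}\label{lem:ring}
If short subsets of $\mathcal A$ have at most $e^{d^2L}$ elements, then either $\mathcal A$ is short, or the image of $\Gamma$ in $\GL(V)$ has order $r^{O(1)}$.
\end{lemma}

\begin{proof}
Suppose first that $\mathcal A$ contains a short non-zero additive group. Enlarge it by repeatedly adding the left or right multiple of an earlier summand by an element of $S_\Gamma$. By doubling, this stops after $O(L)$ steps at a short non-zero ideal $I$. By Burnside's theorem, every non-zero ideal of $\mathcal A$ spans $\operatorname{End}(V)$ over $F$. Hence $\mathcal A$ is a prime ring, and it acts faithfully on the finite set $I$. A finite prime ring is simple, so $\mathcal A=I$.

Otherwise, let $\chi$ be the character by which $Z_0$ acts, and let $S_0\ni1$ be a short symmetric generating set of $Z_0$. Let $Q=O(r^2)$ be the bound of Lemma \ref{lem:scalar}. By that lemma, all elements of $\chi(S_0^{Q^2})$ have order at most $Q$. A field has at most $Q^2$ such elements. So the sets $\chi(S_0^j)$ stabilize by $j=Q^2$, and $|\chi(Z_0)|\le Q^2$.

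The image of $\Gamma$ is now finite and short. Suppose that it contains an element $u$ of order $p$, and take $a$ maximal with $(u-1)^a\neq0$. The elements
$$(u^j-1)(u-1)^{a-1}=j(u-1)^a$$
form a short non-zero additive group, and we are in the first case. If there is no such $u$, the image has no composition factor of Lie type in characteristic $p$. Its order is then $O(Q^2)$.
\end{proof}

\begin{lemma}\label{lem:nil}
There are normal subgroups $H\le N$ of $\Gamma$ such that $H$ is short, $[\Gamma:N]\le r^{O(1)}$, and $N/H$ is nilpotent of step $O(1)$.
\end{lemma}

\begin{proof}
We prove this for $\Gamma/Z_i$, with step at most $i$, by induction. For $i=0$ take $H=N=\Gamma/Z_0$.

For the inductive step, work in $\Gamma/Z_{i+1}$ and put $Z=Z_i/Z_{i+1}$. Let $K\le N$ be the preimages of the two groups already found. Then $K=YZ$ for a short set $Y\ni1$. Let $D\subset K$ consist of $Y^2$, the conjugates of $Y$ by $S_\Gamma$, and the commutators of weight $i+1$ in a short generating set of $N$. The set $E=Z\cap Y^{-1}D$ is short, and $D\subset YE$. Let $Z^*$ be the normal closure of $E$.

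Either $Z^*$ is short, or the centralizer of $Z$ has index $r^{O(1)}$. This is clear if $i=0$ or $E=\{1\}$. Otherwise, the conjugates of a non-trivial element of $E$ by $S_\Gamma^{d^2}$ contain a basis of the module $V$. A short subset of $\mathcal A$ maps each of these basis vectors into a short subset of $Z$, so it has at most $e^{d^2L}$ elements. Lemma \ref{lem:ring} applies. If $\mathcal A$ is short, then so is $Z^*=\sum_{z\in E}\mathcal Az$, by doubling.

\emph{Case 1: $Z^*$ is short.} Put $H=YZ^*$. Since $D\subset H$, this finite set is closed under products and under conjugation by $S_\Gamma$. So it is a short normal subgroup. It contains the listed commutators, so $N/H$ has step at most $i$.

\emph{Case 2: the centralizer of $Z$ has index $r^{O(1)}$.} Intersect $N$, $K$ and $Y$ with this centralizer, and put $H=[K,N]$. Then $N/H$ has step at most $i+1$. We must show that $H$ is short.

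We begin with $K'=[K,K]$, using an argument of Gallagher \cite{Ga}. Since $Z$ is central in $K$, every commutator in $K$ is a commutator of elements of $Y$. The group $K'$ is finite by Schur's theorem. It is therefore also the derived group of the finite quotient $\Phi$ of $\langle Y\rangle$ by a torsion-free central subgroup of finite index. By Frobenius' formula, a product of $j$ independent random commutators in $\Phi$ equals $g\in K'$ with probability
$$\frac1{|\Phi|}\sum_{\psi\in\operatorname{Irr}\Phi}\frac{\psi(g)}{\psi(1)^{2j-1}},$$
which is within $4^{-j}$ of $1/|K'|$. Take $j=\lceil2L\rceil$. The support of this law is short, so $1/|K'|\ge e^{-L}-4^{-j}>4^{-j}$. The support is thus all of $K'$, and $K'$ is short.

In the abelian group $K/K'$, the subgroup $H/K'$ is the sum of the subgroups $\{[k,x]K':k\in K\}$, where $x$ runs over a short generating set of $N$. We may restrict $k$ to $Y$, because $N$ centralizes $Z$. By doubling, $H/K'$ is short, and hence so is $H$.
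\end{proof}

\section{Proof of Theorem \ref{thm:A}: third step}\label{sec:3}

We keep the notation of Section \ref{sec:2}, and reduce the number of generators first in an abelian group.

\begin{lemma}\label{lem:abelian}
Let $W\ni0$ be a finite symmetric subset of an abelian group, with $|M^4\cdot W|\le e^L$. Suppose that every subgroup of order at most $e^L$ is generated by $O(r)$ elements. Then there are $O(r)$ elements of $M^{O(1)}\cdot W$ such that each element of $W$ is an integer combination of them with coefficients of size $M^{O(1)}$.
\end{lemma}

\begin{proof}
Choose a maximal family $w_1,\dots,w_k\in W$ with distinct subset sums. Then $k\le2L\le2M$, and each element of $W$ is a combination of the $w_i$ with coefficients $0,\pm1$. Let $\pi$ be the homomorphism on $\Z^k$ with $\pi(e_i)=w_i$. Let $\mathcal V$ be the real span of $\ker\pi\cap[-M,M]^k$, and put $\Lambda=\mathcal V\cap\ker\pi$.

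Choose $J$ so that $(e_j)_{j\in J}$ is a basis of $\R^k/\mathcal V$ of maximal volume. By Cramer's rule,
\begin{equation}\label{eq:cramer}
x\equiv\sum_{j\in J}c_je_j\pmod{\mathcal V}\quad\text{implies}\quad|c_j|\le\|x\|_1.
\end{equation}
The map $\pi$ is injective on $\{0,\dots,M-1\}^J$, so $|J|\le L/\log M$.

Consider $\Phi=\Z^k/(\Lambda+\Z^J)$. The lattices $\Lambda$ and $\Lambda+\Z^J$ contain real bases of $\mathcal V$ and $\R^k$ respectively, made of vectors in $[-M,M]^k$. So every class of $\Phi$, and every class of $(\mathcal V\cap\Z^k)/\Lambda$, has a representative in $[-kM,kM]^k$. The latter group is embedded by $\pi$ in $M^4\cdot W$, and so has $O(r)$ generators. Since $\Z^k/(\mathcal V\cap\Z^k)\cong\Z^{|J|}$, the group $\Phi$ has $O(r)$ generators too.

Two points of $\{0,\dots,M-1\}^k$ with the same image under $\pi$ are congruent modulo $\Lambda$. This box therefore has at most $e^L$ images in $\Phi$. Expanding in base $M$ and using $M^3>2kM$, we get $|\Phi|\le e^{3L}$.

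Write $\Phi$ as a direct sum of $O(r)$ cyclic groups, with generators $v_i$ of orders $q_i$. The elements $M^lv_i$ with $1\le M^l<q_i$ number at most $O(r)+\log|\Phi|/\log M=O(r)$. They represent all of $\Phi$ with coefficients in $[0,M)$. Lift them to $[-kM,kM]^k$. Each $e_i$ differs from such a combination of the lifts by some $x\in\Lambda+\Z^J$ with $\|x\|_1\le M^{O(1)}$. By \eqref{eq:cramer}, the $\Z^J$-component of $x$ has size $M^{O(1)}$. The images under $\pi$ of the lifts and of the $e_j$, $j\in J$, are the required elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Take $H$ and $N$ from Lemma \ref{lem:nil}. Let $X$ be a short set of left coset representatives of $N$ in $\langle S\rangle$. For $s\in S$ define $\sigma_s\in\operatorname{Sym}(X)$ by $x^{-1}s\sigma_s(x)\in N$. These elements $x^{-1}s\sigma_s(x)$ form a short set $W$. We find $O(r)$ short elements of $N$ in which, modulo a possibly enlarged $H$, every element of $W$ is a word of length $M^{O(1)}$.

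The group $N/H(N\cap Z_0)$ is a nilpotent quotient of a normal subgroup of $\Gamma/Z_0$, so it has order $O(1)$. Using $O(1)$ short coset representatives and the shortness of $H$, we reduce to a short set $W_0\subset N\cap Z_0$.

Given a short $W_i\subset N\cap Z_i$, apply Lemma \ref{lem:abelian} to the image of $W_i\cup W_i^{-1}\cup\{1\}$ in $Z_i/Z_{i+1}$. Lift the resulting elements to short elements of $N\cap Z_i$. Every member of $W_i$ is a word of length $M^{O(1)}$ in the lifts, times an element of a short set $W_{i+1}\subset N\cap Z_{i+1}$. The hypothesis on finite subgroups holds for $i=0$, since finite subgroups of $(F^\times)^d$ have $d$ generators. For $i\ge1$ it holds if $p=0$, as there is no torsion. It also holds if $p\ge M$, as an elementary abelian $p$-group of order at most $e^L$ then has rank at most $r$. In these cases we descend to $Z_h=1$.

If $0<p<M$, we stop at $W_1$ and multiply $H$ by the normal closure of $W_1$ in $\Gamma$. This closure is short. Indeed, build it by adjoining, one at a time, elements of $W_1$ or $S_\Gamma$-conjugates of earlier generators. The group $Z_1$ has step less than $d$ and exponent dividing $p^d$. So any $2L$ short elements of $Z_1$ generate a short subgroup, by collecting commutators. Each enlargement at least doubles the order, so the process stops within $2L$ steps.

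We now have $W\subset HP(u_1,\dots,u_k;N_0)$, with $k=O(r)$, short $u_j\in N$, and $N_0=M^{O(1)}$. Put $P=P(u_1,\dots,u_k;\tau N_0)$. Then $\|s\|_{HP,X}\le1/\tau$ for $s\in S$, and $XHP\subset S^{\tau M^{C_0}}$. Finally $|XHP|=|X||HP|$, because $HP\subset N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Lemma \ref{lem:trap} with $R=(t/65L)^{1/2}$. Each resulting set satisfies $|S^R|\le2e^L$. Put $M=\lfloor t^{\eps/2C_0}\rfloor$ and $\tau=R/M^{C_0}$. If $C$ is large, then $M\ge\max\{L+1,C_0\}$ and $\tau\ge t^{1/2-\eps}$. Theorem \ref{thm:growth}, with $L+1$ in place of $L$, completes the proof.
\end{proof}

\section{The exponent $1/3$ in characteristic zero}\label{sec:zero}

In this section $p=0$ and $L$ is large. Implied constants may also depend on the exponent $B$ below.

\begin{theorem}\label{thm:persist}
Let $S\subset\GL_d(F)$ be $(L,R)$-stable with $R\ge C_dL(\log L)^3$. Then $|S^{L^B}|\le e^{O(L)}$ for every fixed $B$. If Lehmer's conjecture holds, $R\ge C_dL$ suffices.
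\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A} we may assume that $t\le L^{O(1)}$. Increasing the constant in Theorem \ref{thm:B}, we may then assume that $L$ is large. Apply Lemma \ref{lem:trap} with $R=(t/65L)^{1/2}$, and put $M=\lceil L^2\rceil$ and $\tau=t$. Theorem \ref{thm:persist} gives $|S^{\tau M^{C_0}}|\le e^{L'}$ with $L'=O(L)$. Now apply Theorem \ref{thm:growth} with $L'$ in place of $L$, noting that $\log M\asymp\log t$.
\end{proof}

The main tool for Theorem \ref{thm:persist} converts return probabilities into relations. Let $W$ be a finite subset of a group. A word in the letters of $W$ and their formal inverses has an exponent vector in $\Z^W$. Let $\Lambda_j$ be the set of exponent vectors of words of length at most $j$ with value $1$. Note that $\Lambda_i\pm\Lambda_j\subset\Lambda_{i+j}$. From now on $M=\lfloor\sqrt L\rfloor$.

\begin{lemma}\label{lem:cover}
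Suppose that every symmetric probability measure $\nu$ on $\{w^j:w\in W,\ |j|\le M\}$ satisfies
\begin{equation}\label{eq:return}
\nu^{*2K}(1)\ge\exp(-dL-K/\log L)\qquad(K\ge1).
\end{equation}
Then $\{x\in\Z^W:\|x\|_1\le L^B\}$ is covered by $e^{O(L)}$ translates of $\Lambda_{L^{O(1)}}$.
\end{lemma}

\begin{proof}
Fix $w_1,\dots,w_k\in W$ and a symmetric law $\vartheta$ on the integers in $[-a,a]$, where $a\le M$. Consider the walk with steps $w_i^j$, where $i$ is uniform and $j$ has law $\vartheta$. Run it for a Poisson number of steps with mean $2K$. Its exponent vector $\zeta\in\Z^k$ has independent coordinates. There are exactly $2K$ steps with probability at least $1/(5\sqrt K)$. So, with $\Omega=\Lambda_{2Ka}\cap\Z^k$,
\begin{equation}\label{eq:poisson}
\P(\zeta\in\Omega)\ge\exp(-dL-K/\log L)/(5\sqrt K).
\end{equation}

We first reduce to $O(L)$ letters, in the spirit of Chang's lemma. Put $k_0=\lceil C_1L\rceil$ with $C_1$ large. Choose $w_1,w_2,\dots$ for as long as possible subject to
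$$e_{w_i}\notin\Lambda_{4k_0}+\Z e_{w_1}+\dots+\Z e_{w_{i-1}}.$$
Suppose that $k_0$ letters are chosen. Take $k=K=k_0$, $a=1$ and $\vartheta$ uniform on $\{\pm1\}$. Two points of $\Omega$ that agree beyond coordinate $i$ cannot differ by $1$ in coordinate $i$. Expose $\zeta$ from its last coordinate to its first. For $\zeta$ to lie in $\Omega$, each coordinate must avoid one of the values $0,1$, determined by the coordinates already exposed. Thus $\P(\zeta\in\Omega)\le\theta^{k_0}$ for an absolute $\theta<1$, contradicting \eqref{eq:poisson}.

The selection therefore stops at some $k<k_0$. Every $e_w$ differs by an element of $\Lambda_{4k_0}$ from a vector of $\Z^k$ of norm $O(L)$. It remains to cover the vectors of $\Z^k$ of norm $L^{O(1)}$, and we may assume $k\ge1$.

Now take $a=M$ and $\vartheta$ uniform. Put $\kappa=\lceil C_2\log L\rceil$ with $C_2$ large, $K=k\kappa$ and $\sigma=M\sqrt\kappa$. By \eqref{eq:poisson}, $\P(\zeta\in\Omega)\ge e^{-O(L)}$. On $[-\pi,\pi]$ the characteristic function of $\zeta_1$ is
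$$\exp\big(-2\kappa(1-\widehat\vartheta(y))\big)\le\exp\big(-c\kappa\min\{1,M^2y^2\}\big),$$
so the atoms of $\zeta_1$ are $O(1/\sigma)$. Also $\E e^{|\zeta_1|/\sigma}\le2\exp(2\kappa M^2/\sigma^2)=O(1)$. By Markov's inequality, $\Omega'=\{x\in\Omega:\|x\|_1\le C_3L\sigma\}$ still has probability $e^{-O(L)}$ when $C_3$ is large. Hence $|\Omega'|\ge e^{-O(L)}\sigma^k$.

Let $Q=\{0,\dots,M-1\}^k$. The set $Q+\Omega'$ lies in an $\ell^1$ ball of radius $O(L\sigma)$, so
$$|Q+\Omega'|\le e^{O(L)}\sum_{x\in\Z^k}e^{-\|x\|_1/\sigma}\le e^{O(L)}\sigma^k.$$
By Ruzsa's covering lemma, $Q$ is covered by $e^{O(L)}$ translates of $\Omega'-\Omega'\subset\Lambda_{4KM}$. Every vector of norm $L^{O(1)}$ has the form $\sum_{0\le i\le O(1)}M^i(x_i-x_i')$ with $x_i,x_i'\in Q$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
By Claim \ref{cl:stable} and (A), the group $\langle S\rangle$ is virtually solvable. Since $p=0$, the triangularizable subgroup $Z_0$ of Lemma \ref{lem:series} has bounded index. Take a left transversal $X\subset S^{O(1)}$ containing $1$, and put $S'=Z_0\cap X^{-1}SX$. Then $S^j\subset X(S')^j$, and $S'$ is $(L,cR)$-stable. We may therefore assume that $\Gamma=\langle S\rangle$ is upper triangular. Put
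$$Y_j=\{g[s,s']g^{-1}:g\in S^j,\ s,s'\in S\},\quad W_j=\log Y_j,\quad\ell=\lfloor L/(\log L)^{2/3}\rfloor.$$
The $W_j$ are symmetric sets of strictly upper triangular matrices.

\emph{Reduction to commutators.} By Claim \ref{cl:stable}, the set $W=S$ satisfies \eqref{eq:return}. Fix a word of length $L^{O(1)}$ for each translate needed in Lemma \ref{lem:cover}. An element of $S^{L^B}$ is the value of one of these words times the value of a word of length $L^{O(1)}$ with exponent vector zero. Sorting the latter word by swaps of adjacent letters gives
\begin{equation}\label{eq:comm}
|S^{L^B}|\le e^{O(L)}\,|(Y_T)^T|\quad\text{for some integer }T=L^{O(1)}.
\end{equation}

\emph{Linearization.} For strictly upper triangular $x_1,\dots,x_k$, the product $f(z)=e^{zx_1}\cdots e^{zx_k}$ is a polynomial in $z$ of degree less than $d$, and $f'(0)=\sum x_i$. So
\begin{equation}\label{eq:lin}
f(1),\dots,f(d)\text{ determine }x_1+\dots+x_k.
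\end{equation}
Let $\phi$ witness the stability of $S$. If $x=jw$ with $w\in W_\ell$ and $|j|\le M$, then $e^x,\dots,e^{dx}\in S^{2\ell+4dM}$. Hence
$$|(e^x,\dots,e^{dx})|_{\phi^{\otimes d}}\ll(\log L)^{-2/3}.$$
Apply Claim \ref{cl:stable} in $\GL_d(F)^d$ to $\phi^{\otimes d}$, whose squared norm is at least $e^{-dL}$. By \eqref{eq:lin}, whenever a walk with these steps returns to the identity, the corresponding sum of the $x$ is zero. So $W_\ell$ satisfies \eqref{eq:return} in the \emph{additive} group of matrices. Lemma \ref{lem:cover} gives
\begin{equation}\label{eq:sums}
|L^{B'}\cdot W_\ell|\le e^{O_{B'}(L)}\quad\text{for every fixed }B'.
\end{equation}

\emph{The eigenvalues.} Let $V$ be the $F$-span of all the $W_j$, and put $v=\dim V$. If $v=0$, then \eqref{eq:comm} finishes the proof. Otherwise $V$ has a basis in $W_{d^2}$, and an $\Ad(\Gamma)$-invariant complete flag $0=V_0\subset\dots\subset V_v=V$. Let $\chi_i$ be the character of $V_i/V_{i-1}$. For $a\in\Z\Gamma$, the number $\chi_i(a)$ is determined by the action of $a$ on this basis.

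By \eqref{eq:sums}, the sums of at most $L^2$ elements of $\chi_i(S^{\ell-d^2})$ take $e^{O(L)}$ values. So $\chi_i(S^{\ell-d^2})$ spans a $\Q$-space of dimension $O(L/\log L)$. This is less than $\ell-d^2$, so the spans of the sets $\chi_i(S^j)$ have already stabilized. Thus $\chi_i(\Gamma)$ lies in a number field of degree $O(L/\log L)$.

Let $s\in S$, $y\in W_{d^2}$ and $J=\lfloor cR\rfloor$ with $c$ small. For $\epsilon_j\in\{0,1\}$ and $z\in\{1,\dots,d\}$, the product $\prod_{j<J}s^je^{z\epsilon_jy}s^{-j}$ telescopes to an element of $S^R$. By \eqref{eq:lin}, the sums $\sum_{j<J}\epsilon_j\Ad(s^j)y$ take at most $(2e^L)^d$ values. Hence the sums $\sum_{j<J}\epsilon_j\chi_i(s)^j$ take $e^{O(L)}$ values. By (D),
$$\min\{1,m(\chi_i(s))\}\ll_dL/R.$$
Dobrowolski's bound, or Lehmer's conjecture when only $R\ge C_dL$ is assumed, shows that $\chi_i(s)$ is a root of unity. So $\chi_i(\Gamma)$ is cyclic, of an order $q_i$ with $\varphi(q_i)\ll L/\log L$. In particular $q_i\ll L\log\log L/\log L=o(\ell)$.

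\emph{Shortening the conjugators.} Let $g$ be a word in $S$ of length $k>\ell$. Cut it as $g_1\cdots g_v$, with pieces of length at least $\lfloor k/v\rfloor$. Choose $g_i'\in S^{q_i}$ with $\chi_i(g_i')=\chi_i(g_i)$. Then $\Ad g_i-\Ad g_i'$ maps $V_i$ into $V_{i-1}$, so
$$(\Ad g_1-\Ad g_1')\cdots(\Ad g_v-\Ad g_v')=0\quad\text{on }V.$$
Expanding expresses $\Ad g$ as a signed sum of $2^v-1$ operators $\Ad g'$, where each $g'$ has length at most $(1-\frac1{2v})k$. After $O(\log L)$ iterations we obtain
\begin{equation}\label{eq:shorten}
W_{L^{B'}}\subset L^{O_{B'}(1)}\cdot W_\ell\quad\text{for every fixed }B'.
\end{equation}

\emph{Conclusion.} Let $y_1,\dots,y_T\in Y_T$. By the Baker--Campbell--Hausdorff formula, a fixed integer multiple of $\log(y_1\cdots y_T)$ is a signed sum of $T^{O(1)}$ nested brackets of the $\log y_i$, each of weight less than $d$. Moreover $\operatorname{ad}(\log y_i)=\log\Ad y_i$ is a polynomial in $\Ad y_i$, with degree and rational coefficients depending only on $d$. So, for a positive integer $b$ depending only on $d$,
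$$b\log(y_1\cdots y_T)\in L^{O(1)}\cdot W_{L^{O(1)}}.$$
By \eqref{eq:shorten} and \eqref{eq:sums}, $|(Y_T)^T|\le e^{O(L)}$. Together with \eqref{eq:comm}, this proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:C} and Corollary \ref{cor}}\label{sec:last}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Under Lehmer's conjecture, the proof of Theorem \ref{thm:B} works for $t\ge CL^3$, by the last assertion of Theorem \ref{thm:persist}.

For the other assertions, let $\alpha$ be $2$ or an algebraic unit that is not a root of unity, and write $m=m(\alpha)>0$. In the affine group, viewed inside $\GL_2(\C)$, put $a(z)=\alpha z$ and $b(z)=z+1$. Let every step be uniform on $\{1,a^{\pm1},b^{\pm1}\}$.

For $1\le k\le n$, the exponent of $a$ stays in $[-k,k]$ with probability at least $\exp(-O(n/k^2))$. On this event the translation part of the product is $\sum_{|i|\le k}n_i\alpha^i$, with integers $n_i$ satisfying $\sum|n_i|\le n$. There are at most $n^{O_\alpha(1)}e^{2km}$ such numbers. For $\alpha=2$, they are multiples of $2^{-k}$ of size at most $n2^k$. For a unit, they are algebraic integers bounded by $n\max\{|\alpha'|,|\alpha'|^{-1}\}^k$ in the embedding $\alpha\mapsto\alpha'$, and the product of these maxima is $e^{2m}$.

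Take $k=\lceil(n/m)^{1/3}\rceil$, with $n$ large in terms of $\alpha$. Then $\rho\ge e^{-L}$ for $L=C_1m^{2/3}n^{1/3}$, where $C_1$ is absolute.

With $\delta=1/6$ not even one step can be confined. Otherwise a conjugate of $\langle a,b\rangle$ would consist of elements of finite norm, whereas this group is not virtually nilpotent. All indices must therefore be deleted, which requires
$$t\ge n/6=L^3/(6C_1^3m^2).$$
The choice $\alpha=2$ proves the first assertion. If Theorem \ref{thm:B} holds with $t=CL^3$, then $m(\alpha)\ge(6C_1^3C)^{-1/2}$ for all these units. Non-zero non-units have $m(\alpha)\ge\log2$, so Lehmer's conjecture follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that the bound fails. Put $L=2+\log\rho^{-1}$, $\delta=p_0$, $\eps=1/4$ and $t=p_0n/(3w)$. Then $(3t)^c>L$, so $t\ge L^C$ if $c$ is small. Theorem \ref{thm:A} deletes at most $n/(3w)$ indices. Some remaining interval $(a,b]$ thus has length at least $w$, and its pair satisfies $|X||H|\le2e^L<15/\rho<s$.

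Let $\Gamma^*$ be the group of elements of finite norm. It contains each $g_{i-1}A_ig_i^{-1}$. Since $1\in A_i$, it contains each $g_{i-1}g_i^{-1}$, and hence each $g_aA_ig_a^{-1}$. So the group generated by $w$ consecutive supports has a subgroup of index at most $|X|$ inside a conjugate of $\langle HP\rangle$. That subgroup is nilpotent modulo a normal subgroup of order at most $|H|$, contrary to the hypothesis.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} O. Becker and E. Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, arXiv:2512.15364.
\bibitem{Br2} E. Breuillard, \emph{On uniform exponential growth for solvable groups}, Pure Appl. Math. Q. 3 (2007).
\bibitem{Br} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.
\bibitem{BGTlin} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).
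\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).
\bibitem{BV} E. Breuillard and P. Varj\'u, \emph{Entropy of Bernoulli convolutions and uniform exponential growth for linear groups}, J. Anal. Math. 140 (2020); arXiv:1510.04043.
\bibitem{Do} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).
\bibitem{EMPS} S. Eberhard, B. Murphy, L. Pyber and E. Szab\'o, \emph{Growth in linear groups}, arXiv:2107.06674.
\bibitem{Er} P. Erd\H os, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945).
\bibitem{Ga} P. X. Gallagher, \emph{The generation of the lower central series}, Canad. J. Math. 17 (1965).
\bibitem{JS} T. Ju\v skevi\v cius and G. \v Semetulskis, \emph{Optimal Littlewood--Offord inequalities in groups}, arXiv:1707.01085.
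\bibitem{Ko} S. V. Konyagin, \emph{Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. 198 (1992).
\bibitem{LP} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).
\bibitem{Mi} J. Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. 2 (1968).
\bibitem{Ng} H. H. Nguyen, \emph{Anti-concentration of inhomogeneous random walks}, arXiv:1508.01393.
\bibitem{NV} H. H. Nguyen and V. Vu, \emph{Optimal inverse Littlewood--Offord theorems}, Adv. Math. 226 (2011).
\bibitem{PS} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016).
\bibitem{Tao} T. Tao, \emph{Inverse theorems for sets and measures of polynomial growth}, arXiv:1507.01276.
\bibitem{TV} T. Tao and V. Vu, \emph{Inverse Littlewood--Offord theorems and the condition number of random discrete matrices}, Ann. of Math. 169 (2009).
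\bibitem{TiepVu} P. H. Tiep and V. Vu, \emph{Non-abelian Littlewood--Offord inequalities}, Adv. Math. 302 (2016).
\end{thebibliography}

\end{document}
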